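\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\newcommand{\zws}{{\rm II}_1}
\newcommand{\comp}{\mathbb{C}}
\newcommand{\ov}{\overline}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pf}{\noindent\textbf{Proof:\ }}
\newcommand{\eop}{\nobreak\hfill$\blacksquare$\medskip}

\title{An Index Theorem for Triangles of $\zws$-Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N\subset P\subset M$ be $\zws$-factors with finite index, and let
$p\in N'\cap M$ be a non-zero projection whose conditional expectations onto
$P$ and onto $P'$ are scalars. We study the square roots $x,y,z$ of the
indices $[P:N]$, $[M:P]$ and $[pMp:Np]$. Either $x,y,z\ge 2$ and
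$x^2+y^2+z^2-xyz\le 4$, or $(x,y,z)$ belongs to an explicit discrete series.
The whole discrete series occurs in the hyperfinite factor, and so does every
triple of the first kind whose mutation class has no entry below $24$. As a
consequence, $\operatorname{arcosh}(d/2)$, where $d$ is the statistical
dimension, satisfies the triangle inequalities along every fusion rule which
is not of Temperley--Lieb type. We also obtain a new restriction on the four
indices of a commuting square of factors.
\end{abstract}

\section*{Introduction}
A subfactor of finite index can be studied through the $C^*$-tensor category
of its bimodules. R.~Schaflitzel \cite{S} proposed to classify the finite
categories first and then the subfactors belonging to each of them. He
carried out the second step for the representation category of a finite
group, where all indices are integers of the form $[G:H]\,r^2$. For a general
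category the basic numerical information is V.F.R.~Jones' theorem \cite{J}:
the square root of the index of a non-zero bimodule lies in
\[ \cJ=\{2\cos(\pi/n):\ n\ge 3\}\cup[2,\infty), \]
and every such value occurs.

Jones' theorem concerns one bimodule, whereas a fusion rule
$Z\subset X\otimes Y$ involves three. This suggests two questions:
\begin{itemize}
\item[1)] Which triples of indices can be linked by a fusion rule?
\item[2)] Which indices can occur together in a commuting square of factors?
\end{itemize}
Both lead to a projection on $X\otimes Y$ whose two partial traces are
scalars. We call such a configuration a triangle. Let $x,y,z$ be the square
roots of its three indices. Our main result says that the form
\[ m(x,y,z)=x^2+y^2+z^2-xyz \]
separates a continuous range from a discrete series. The continuous range is
given by $x,y,z\ge2$ and $m\le 4$. Outside this range we determine all triples
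which occur, and we show that every triangle is produced from a pair of
bimodules by elementary operations. Inside it we construct a triangle for
each triple whose mutation class stays above $24$. The classification is not
complete: some of the remaining triples do not occur, and we do not determine
all those which do.

The closest earlier result is due to S.~Popa \cite{Po}. He considered
projections with one scalar expectation $r$ in a subfactor of index $a$,
showed that only a discrete sequence of values with $r(1-r)<1/a$ is possible,
and applied this to commuting squares. His argument alternates the basic
construction with the passage to the complementary projection. In our terms
it keeps one edge of a triangle fixed. The second scalar expectation allows
us to move all three edges, and the bound becomes
\[ r(1-r)\ \ge\ \frac1a+\frac1b-\frac4{ab}, \]
where $b$ is the index of the second inclusion.

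For finite dimensional Hilbert spaces, our operation is the castling
transform of M.~Sato and T.~Kimura \cite{SK}. J.~Bryan, Z.~Reichstein and
M.~Van Raamsdonk \cite{BRV} used it to decide which dimensions admit a tensor
with scalar marginals. The theorem below is a counterpart of their result for
continuous dimensions. The numerical dichotomy in Lemma~\ref{Lnum} is known
from the mutation of quivers with three vertices, see \cite{BBH} for integers
and \cite{FT} for real numbers. We include its short proof.

\section{Preliminaries}
\subsection{Bimodules and partial traces}\label{Sbim}
All factors are of type $\zws$, and $R$ is the hyperfinite one. A bimodule is
always an $(A,B)$-bimodule $X$ over two factors for which
$\lambda(X)=\dim{}_AX$ and $\rho(X)=\dim X_B$ are finite. We write $XY$ for
the relative tensor product, $\ov X$ for the conjugate, $\iota$ for a unit
bimodule, $(X,X')$ for the intertwiners from $X$ to $X'$, and $S\times T$ for
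the tensor product of intertwiners. See \cite{Bi} for these notions.

The numbers $\lambda$ and $\rho$ are additive and multiplicative, and
conjugation interchanges them. Put
\[ \delta(X)=\sqrt{\lambda(X)\rho(X)} . \]
Then $\delta(X)^2$ is the Jones index of $A$ in the commutant of the right
action. Hence $\delta(X)\in\cJ$ for $X\ne0$, and each element of $\cJ$ is
attained by an $(R,R)$-bimodule \cite{J}. We have
$\delta(XY)=\delta(X)\delta(Y)$ and
\begin{equation}\label{Esum}
\delta(X\oplus Y)\ge\delta(X)+\delta(Y).
\end{equation}
For non-zero $X,Y$, equality holds in (\ref{Esum}) if and only if the ratio
$\lambda/\rho$ is the same for $X$ and $Y$. The bimodule $X$ is invertible if
and only if $\delta(X)=1$. For irreducible $X$, the number $\delta(X)$ is the
statistical dimension.

The traces of the factors determine solutions $c_X\in(\iota,\ov XX)$ and
$\bar c_X\in(\iota,X\ov X)$ of the conjugate equations, with
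$c_{\ov X}=\bar c_X$. They form a unitary dual functor in the sense of
\cite{Pe}, which need not be spherical. For $T\in(XY,XY)$ define the partial
traces
\begin{align*}
\Phi_X(T)&=(c_X^*\times\one)(\one\times T)(c_X\times\one)\in(Y,Y),\\
\Psi_Y(T)&=(\one\times\bar c_Y^*)(T\times\one)(\one\times\bar c_Y)\in(X,X).
\end{align*}
These maps are faithful and positive, and they are bimodule maps over $(Y,Y)$
and $(X,X)$ respectively. We need the following standard properties.
\begin{itemize}
\item[(a)] $\Phi_X(q)=\lambda(qX)$ and $\Psi_X(q)=\rho(qX)$ for each
projection $q\in(X,X)$.
\item[(b)] $\Phi_{XY}=\Phi_Y\Phi_X$ and $\Psi_{XY}=\Psi_X\Psi_Y$. On $(XY,XY)$
we also have $\Psi_Y\Phi_X=\Phi_X\Psi_Y$.
\item[(c)] $\Phi_X((S\times\one)T)=\Phi_{X'}(T(S\times\one))$ for
$S\in(X',X)$ and $T\in(XY,X'Y)$.
\item[(d)] $\Phi_X(\bar c_X\bar c_X^*)=\one_{\ov X}$ and
$\Psi_{\ov X}(\bar c_X\bar c_X^*)=\one_X$.
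\end{itemize}

\subsection{Triangles}\label{Stri}
A \emph{triangle} $(X,Y,p)$ consists of two composable bimodules and a
non-zero projection $p\in(XY,XY)$ such that $\Phi_X(p)$ and $\Psi_Y(p)$ are
scalars. Its \emph{edges} are $X$, $Y$ and $Z=p(XY)$. Its \emph{type} is
\[ (x,y,z)=(\delta(X),\delta(Y),\delta(Z)). \]
The triangle is called \emph{trivial} if $p=\one$.

By the last identity in (b) there is a single number $r\in(0,1]$, the
\emph{ratio} of $p$, such that
\begin{equation}\label{Eratio}
\Phi_X(p)=r\lambda(X)\one,\qquad \Psi_Y(p)=r\rho(Y)\one .
\end{equation}
From (a) and (b) we get $\lambda(Z)=r\lambda(X)\lambda(Y)$ and
$\rho(Z)=r\rho(X)\rho(Y)$. Thus
\begin{equation}\label{Ez} z=rxy. \end{equation}
If $X$ and $Y$ are irreducible, every non-zero projection in $(XY,XY)$ gives a
triangle.

For factors $N\subset P\subset M$ take $X={}_NL^2(P)_P$ and
$Y={}_PL^2(M)_M$. Then $(XY,XY)=N'\cap M$. Up to normalization, $\Psi_Y$ is
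the expectation onto $P$ preserving the trace of $M$, and $\Phi_X$ is the
expectation onto $P'$ preserving the trace of $N'$. So a triangle is a
projection as in the abstract, and
\[ x^2=[P:N],\qquad y^2=[M:P],\qquad z^2=[pMp:Np]. \]

\subsection{Two sets of triples}\label{Ssets}
A \emph{mutation} of a triple replaces one entry by the product of the other
two minus that entry, for example $(x,y,z)\mapsto(x,y,xy-z)$. Mutations and
permutations preserve $m(x,y,z)$. The \emph{continuous range} is
\[ \cC=\{(x,y,z):\ x,y,z\ge2,\ \ m(x,y,z)\le4\}. \]
If $x=2\cosh\alpha$ and $y=2\cosh\beta$, then
\begin{equation}\label{Efac}
m(x,y,z)-4=\bigl(z-2\cosh(\alpha+\beta)\bigr)\bigl(z-2\cosh(\alpha-\beta)\bigr).
\end{equation}
So a triple with entries $\ge2$ lies in $\cC$ exactly when the numbers
$\operatorname{arcosh}(x/2)$, $\operatorname{arcosh}(y/2)$ and
$\operatorname{arcosh}(z/2)$ satisfy the triangle inequalities. The map
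$z\mapsto xy-z$ reflects the interval between the two roots in (\ref{Efac}).
Hence $\cC$ is invariant under mutations.

The \emph{discrete series} $\cD$ consists of the triples which can be reached
from some $(u,v,uv)$, with $u,v\in\cJ$, by permutations and mutations passing
only through triples with positive entries. It is contained in a countable
union of surfaces. It is disjoint from $\cC$, because $(u,v,uv)$ has a
mutation with a zero entry.

\subsection{Jones--Wenzl bimodules}\label{SJW}
Let $U\neq0$ be a bimodule. Put $U_j=U$ for even $j$ and $U_j=\ov U$ for odd
$j$. Let $U^{(j)}\subset U_{j-1}\cdots U_1U_0$ be the range of the
Jones--Wenzl projection \cite{J,W}, with $U^{(0)}=\iota$ and $U^{(-1)}=0$.
Put $k=\infty$ if $\delta(U)\ge2$, and otherwise define $k$ by
$\delta(U)=2\cos(\pi/(k+2))$. Then $U^{(j)}\ne0$ exactly for $0\le j\le k$,
and in this range
\begin{equation}\label{EJW}
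U_jU^{(j)}\cong U^{(j-1)}\oplus U^{(j+1)} .
\end{equation}
If $k$ is finite, $U^{(k)}$ is invertible. For $0\le n<k$, the
Temperley--Lieb fusion rules express $U^{(n+1)}\ov{U^{(n)}}$ as a direct sum
of $\min(n,k-n-1)+1$ non-zero bimodules.

\section{The Theorem}
\subsection{Operations on triangles}\label{Sop}
Let $(X,Y,p)$ be a triangle with third edge $Z$. We attach three triangles to
it.
\begin{itemize}
\item The \emph{conjugate} $(\ov Y,\ov X,\ov p)$ has type $(y,x,z)$.
\item The \emph{rotation} $(Z,\ov Y,p_1)$ has type $(z,y,x)$. Here $p_1$
projects onto the copy of $X$ in $Z\ov Y$ given by Frobenius reciprocity.
Lemma~\ref{Lrot} shows that this is a triangle.
\item If $p\ne\one$, the \emph{complement} $(X,Y,\one-p)$ has ratio $1-r$. By
(\ref{Ez}) its type is $(x,y,xy-z)$.
\end{itemize}
The first two operations realize all permutations of the type. So any edge
can be moved into the third position and replaced by its complement, provided
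that the complement is not zero. We call this the \emph{mutation} of that
edge.

Keep $X$ fixed and mutate the other two edges alternately. This produces
bimodules $\ldots,Y_{-1},Y_0=Y,Y_1=Z,Y_2,\ldots$ with
\begin{equation}\label{Echain}
X_jY_j\cong Y_{j-1}\oplus Y_{j+1},\qquad
\delta(Y_{j-1})+\delta(Y_{j+1})=x\,\delta(Y_j),
\end{equation}
where $X_j$ is alternately $X$ and $\ov X$. In each direction the sequence
continues unless a zero term is reached. If a zero term occurs, we say that
the triangle is of \emph{Temperley--Lieb type} with respect to $X$. The same
definition applies to the other edges.

Let $V$ be the term next to the zero. Comparing (\ref{Echain}) with
(\ref{EJW}) shows that the edges of such a triangle are, up to order and
conjugation,
\begin{equation}\label{ETL} U,\qquad U^{(n)}V,\qquad U^{(n+1)}V \end{equation}
for some $n\ge0$, where $U$ is $X$ or $\ov X$. The case $n=0$ is a trivial
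triangle.

\begin{thm}\label{Th}
Let $(x,y,z)$ be a triple of positive numbers.
\begin{itemize}
\item[(i)] Suppose $(x,y,z)\notin\cC$. Then it is the type of a triangle if
and only if it belongs to $\cD$. Every triangle of this type arises from a
trivial triangle by finitely many conjugations, rotations and complements.
\item[(ii)] Suppose $(x,y,z)\in\cC$, and all entries of all triples obtained
from it by finite sequences of mutations are at least $24$. Then it is the
type of a triangle.
\item[(iii)] For $4<y^2<4.2$, the triple $(2,y,y)$ lies in $\cC$ but is not the
type of a triangle.
\end{itemize}
In (i) and (ii) the triangles can be chosen to consist of $(R,R)$-bimodules.
\end{thm}

\begin{cor}\label{Cfus}
Let $X,Y,Z$ be irreducible bimodules with $Z\subset XY$. Then exactly one of
the following holds.
\begin{itemize}
\item[(i)] All three indices are at least $4$, and
$\ell=\operatorname{arcosh}(\delta/2)$ satisfies
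\[ |\ell(X)-\ell(Y)|\le\ell(Z)\le\ell(X)+\ell(Y). \]
\item[(ii)] The triangle $Z\subset XY$ is of Temperley--Lieb type with respect
to one of its edges, so that the edges have the form (\ref{ETL}).
\end{itemize}
\end{cor}

\begin{cor}\label{Csq}
Let $N\subset P,Q\subset M$ be a commuting square of $\zws$-factors with
$[M:N]<\infty$. Put $a=[M:P]$, $b=[M:Q]$ and $r=[P:N]/[M:Q]$. Then either
$a,b\ge4$ and
\begin{equation}\label{Esq}
r(1-r)\ \ge\ \frac1a+\frac1b-\frac4{ab},
\end{equation}
or $(\sqrt a,\sqrt b,r\sqrt{ab})$ belongs to $\cD$. No irreducibility or
extremality is assumed.
\end{cor}

\subsection{Remarks}
(1) There is no commuting square of factors with
\[ [M:P]=9,\qquad [M:Q]=36,\qquad [P:N]=31,\qquad [Q:N]=31/4 . \]
Jones' theorem allows all four indices. The ratio $r=31/36$ satisfies
$r(1-r)>1/9$, so it lies in the range which the one-sided bound of \cite{Po}
leaves open. But the type $(3,6,31/2)$ mutates to $(3,6,5/2)$ and then to
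$(3,3/2,5/2)$, and $3/2\notin\cJ$.

\medskip\noindent
(2) Theorem~\ref{Th}(i) is also a rigidity statement. Suppose that the trivial
triangle found there has edges $U$, $V$ and $UV$. Then every edge of the given
triangle is a summand of a word in $U$, $V$ and their conjugates.

\medskip\noindent
(3) The proofs of the restrictions in Theorem~\ref{Th}(i) and
Corollary~\ref{Cfus} use only the categorical properties listed in
Sections~\ref{Sbim} and~\ref{SJW}. They therefore apply to every $C^*$-tensor
category with conjugates and irreducible unit. There one takes the standard
solutions of \cite{LR}, and $\lambda=\rho=\delta$ is the statistical
dimension.

\medskip\noindent
(4) The bimodules constructed for Theorem~\ref{Th}(ii) are reducible in
general, so the theorem does not decide which triples in $\cC$ come from
irreducible bimodules. The constant $24$ has not been optimized. Part (iii)
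shows that some hypothesis of this kind is needed, and the following question
remains open:

\medskip
{\em Which triples in $\cC$ with an entry between $2$ and $24$ are types of
triangles?}

\section{The Proof of the Theorem}
We begin by justifying the rotation. Both scalar conditions are needed here,
and they are reproduced in the new triangle.

\begin{lem}\label{Lrot}
Let $(X,Y,p)$ be a triangle with ratio $r$. Let $t\in(Z,XY)$ be the inclusion
of the third edge, and put
\[ t_1=(t^*\times\one_{\ov Y})(\one_X\times\bar c_Y)\in(X,Z\ov Y). \]
Then $p_1=(r\rho(Y))^{-1}t_1t_1^*$ is a projection whose range is isomorphic
to $X$, and $(Z,\ov Y,p_1)$ is a triangle. Rotating twice gives back
$(X,Y,p)$.
\end{lem}

\pf By (\ref{Eratio}) we have $t_1^*t_1=\Psi_Y(tt^*)=r\rho(Y)\one_X$. So $t_1$
is a non-zero multiple of an isometry, which proves the first assertion.

Write $e=\bar c_Y\bar c_Y^*$, so that
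$t_1t_1^*=(t^*\times\one)(\one_X\times e)(t\times\one)$. Property (d) gives
\[ \Psi_{\ov Y}(t_1t_1^*)=t^*\bigl(\one_X\times\Psi_{\ov Y}(e)\bigr)t=\one_Z . \]
Using (c), (b), (\ref{Eratio}) and (d), in this order, we obtain
\begin{align*}
\Phi_Z(t_1t_1^*)
&=\Phi_{XY}\bigl((\one_X\times e)(p\times\one_{\ov Y})\bigr)
 =\Phi_Y\bigl(e\,(\Phi_X(p)\times\one_{\ov Y})\bigr)\\
&=r\lambda(X)\,\Phi_Y(e)=r\lambda(X)\one_{\ov Y}.
\end{align*}
Thus both partial traces of $p_1$ are scalars. Finally, the conjugate
equations give $(t_1^*\times\one_Y)(\one_Z\times\bar c_{\ov Y})=t$. Hence the
second rotation has the projection $p$. \eop

\begin{lem}\label{Lnum}
(i) Let $0<x<2$. No sequence $(y_j)_{j\ge0}$ of positive numbers satisfies
$y_{j-1}+y_{j+1}=xy_j$ for all $j\ge1$.

\noindent
(ii) Let $2\le x\le y\le z$ and $m=m(x,y,z)>4$. Then $z'=xy-z$ satisfies
\[ z'<2y/x\qquad\text{and}\qquad z-z'\ge2\sqrt{m-4}. \]
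\end{lem}

\pf (i) Write $x=2\cos\theta$ with $0<\theta<\pi/2$. Then
$y_j=C\sin(j\theta+\varphi)$ for some real $C$ and $\varphi$. This is not
positive for all $j$.

(ii) The function $f(s)=s^2-xys+x^2+y^2$ is decreasing for $s\le xy/2$, and
$f(z)=f(z')=m$. If $z\le xy/2$, then
\[ m\le f(y)=x^2-(x-2)y^2\le x^2(3-x)\le4, \]
contrary to the assumption. So $z'<xy/2<z$. Since $2y/x\le xy/2$ and
\[ f(2y/x)=x^2-\frac{y^2}{x^2}\,(x^2-4)\le4<f(z'), \]
we get $z'<2y/x$. The second inequality follows from
\[ (z-z')^2=(x^2-4)(y^2-4)+4(m-4). \]
\eop

\noindent\textbf{Proof of Theorem~\ref{Th}(i):\ }
Given $u,v\in\cJ$, choose $(R,R)$-bimodules $U,V$ with $\delta(U)=u$ and
$\delta(V)=v$. The trivial triangle $(U,V,\one)$ has type $(u,v,uv)$. Applying
the operations of Section~\ref{Sop} to it, we obtain every element of $\cD$.

Conversely, let $\Delta$ be a triangle from which no trivial triangle can be
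reached. We show that its type is in $\cC$. Every sequence of mutations can be
applied to $\Delta$, since a zero complement never occurs. By (\ref{Echain})
and Lemma~\ref{Lnum}(i), all edges of all resulting triangles have
$\delta\ge2$. These triangles share the same value $m$. If $m>4$, then by
Lemma~\ref{Lnum}(ii) the mutation of a largest edge lowers $x+y+z$ by at least
$2\sqrt{m-4}$. This can be repeated indefinitely, which is impossible. Hence
$m\le4$.

So a triangle whose type is not in $\cC$ can be transformed into a trivial
one. The two factors $U,V$ of that trivial triangle have
$\delta(U),\delta(V)\in\cJ$ by Jones' theorem. All three operations are
involutions, so we can reverse the steps. This proves (i). \eop

We turn to existence in the continuous range. Two observations will be used.

First, by (d) the projection $e_V$ onto the range of $\bar c_V$ makes
$(V,\ov V,e_V)$ a triangle with ratio $\delta(V)^{-2}$.

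Second, if $(X,Y,p)$ is a triangle, then by (b) so is
\begin{equation}\label{Eout} (UX,\ YW,\ \one_U\times p\times\one_W), \end{equation}
and it has the same ratio.

\begin{lem}\label{Lex}
For each $r\in(1/4,1/2]$ there is a triangle of $(R,R)$-bimodules with ratio
$r$ and $x=y<12$.
\end{lem}

\pf Write $16r=k+h$ with $k\in\{4,5,6,7\}$ and $0<h\le1$. Put $s=h/4$ if
$h\ge1/2$, and $s=(1-h)/4$ otherwise. Then $1/8\le s\le1/4$, so there is an
$(R,R)$-bimodule $V$ with $\delta(V)^2=1/s$.

Choose projections $f_1,\ldots,f_{16}\in(V\ov V,V\ov V)$ as follows.
\begin{itemize}
\item If $h\ge1/2$, take $k$ copies of $\one$ and four copies of $e_V$.
\item If $h<1/2$, take $k-3$ copies of $\one$ and four copies of $\one-e_V$.
\end{itemize}
Let the remaining $f_j$ be zero. Each $f_j$ has scalar partial traces. Their
ratios, counting $0$ for a zero projection, add up to $k+4s$ in the first case
and to $k+1-4s$ in the second. In both cases the sum is $16r$.

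Let $\Omega=\frac12\sum_{i=1}^4\xi_i\otimes\xi_i$, where $(\xi_i)$ is the
standard basis of $\comp^4$. Let $w_1,\ldots,w_{16}$ be the Weyl unitaries,
which form an orthogonal basis of $M_4(\comp)$. The vectors
$(w_j\otimes\one)\Omega$ are an orthonormal basis of
$\comp^4\otimes\comp^4$. Both partial traces of each corresponding rank one
projection $b_j$ equal $\frac14\one$.

Now put
\[ X=\comp^4\otimes V,\qquad Y=\comp^4\otimes\ov V,\qquad
p=\sum_{j=1}^{16}b_j\otimes f_j . \]
Then $p$ is a projection, and
\[ \Phi_X(p)=\frac14\sum_j\Phi_V(f_j)=4r\lambda(V)\one=r\lambda(X)\one . \]
In the same way $\Psi_Y(p)=r\rho(Y)\one$. Finally
$x=y=4/\sqrt s\le4\sqrt8<12$. \eop

\noindent\textbf{Proof of Theorem~\ref{Th}(ii):\ }
By Section~\ref{Sop} we may replace the triple by any permutation or mutation
of it. Arrange $x\le y\le z$. If $z>xy/2$, replace $z$ by $z'=xy-z$. If
$z'\ge y$, then $x\le y\le z'\le xy/2$. Otherwise the sum of the entries has
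dropped by more than $xy/2-y\ge11\cdot24$, and we repeat the step. After
finitely many steps we reach
\[ 24\le x\le y\le z\le xy/2 . \]

Suppose $z\le xy/4$. The numbers $xz/y$, $xy/z$ and $yz/x$ are all at least
$4$. Choose $(R,R)$-bimodules $U,V,W$ having these three indices, in this
order. Then $(UV,\ov VW,\one\times e_V\times\one)$ is a triangle of type
$(x,y,z)$.

Suppose $z>xy/4$. Apply Lemma~\ref{Lex} to $r=z/(xy)$, and let $x_0<12$ be the
common value of $\delta$ on the first two edges of the resulting triangle.
Since $x/x_0$ and $y/x_0$ exceed $2$, there are $(R,R)$-bimodules $U,W$ with
$\delta(U)=x/x_0$ and $\delta(W)=y/x_0$. By (\ref{Ez}), the triangle
(\ref{Eout}) has type $(x,y,z)$. \eop

\noindent\textbf{Proof of Theorem~\ref{Th}(iii):\ }
We have $m(2,y,y)=4$, so the triple lies in $\cC$. Suppose that $(X,Y,p)$ has
this type. Then $r=1/2$.

By (\ref{Esum}), a bimodule with $\delta=2$ is either irreducible or a sum of
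two invertible bimodules with the same ratio $\lambda/\rho$. Since
$2<y<1+\sqrt2$, the bimodule $Y$ is either irreducible or a sum $Y_1\oplus Y_2$
of invertible bimodules with $\rho(Y_1)\ne\rho(Y_2)$.

Assume that $Y=Y_1\oplus Y_2$. We have $\delta(XY_i)=2$, so all irreducible
summands of $XY_i$ have the same ratio $\lambda/\rho$ as $XY_i$ itself. This
ratio is different for $i=1$ and $i=2$. Hence
$p=(p_1\times\one)\oplus(p_2\times\one)$ with projections $p_i\in(X,X)$. Now
(\ref{Eratio}) reads
\[ \rho(Y_1)p_1+\rho(Y_2)p_2=\tfrac12\bigl(\rho(Y_1)+\rho(Y_2)\bigr)\one . \]
So $p_1$ and $p_2$ commute. Comparing eigenvalues gives
$\rho(Y_1)=\rho(Y_2)$, a contradiction.

Assume that $Y$ is irreducible. Since $\Psi_Y(p)$ is a scalar and
$p\ne0,\one$, the projection $p$ does not lie in $(X,X)\times\one$. Therefore
\[ \dim(\ov XX,Y\ov Y)=\dim(XY,XY)>\dim(X,X). \]
So $\ov XX$ and $Y\ov Y$ share an irreducible summand $T\not\cong\iota$.

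Irreducible subfactors are extremal. It follows that all summands of $\ov XX$
and of $Y\ov Y$ have $\lambda=\rho$, and $\delta$ is additive on them. The only
ways of writing $3$ as a sum of elements of $\cJ$ are $3$, $2+1$ and $1+1+1$.
Thus $\delta(T)\in\{1,2,3\}$.

If $\delta(T)$ is $3$ or $2$, the complement of $\iota\oplus T$ in $Y\ov Y$
has $\delta$ in $(0,0.2)$ or in $(1,1.2)$. This contradicts Jones' theorem.

If $\delta(T)=1$, the invertible summands of $Y\ov Y$ form a group of order
$g\in\{2,3,4\}$. In the irreducible subfactor of index $y^2$ defined by $Y$,
the normalizer generates an intermediate factor which has index $g$ over the
subfactor \cite{PP}. So $y^2/g$ is a Jones index. But $y^2/g$ lies in
$(2,2.1)$, $(4/3,1.4)$ or $(1,1.05)$, and none of these intervals contains a
Jones index. \eop

The theorem is proved. For Corollary~\ref{Cfus} we have to show that an
irreducible triangle cannot move far from the family (\ref{ETL}).

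\begin{lem}\label{Lirr}
Let $\Delta'$ be a triangle with irreducible edges which is of Temperley--Lieb
type with respect to the edge $U$. Suppose that the mutation of $U$ produces
an irreducible bimodule. Then $\Delta'$ is also of Temperley--Lieb type with
respect to one of its other two edges.
\end{lem}

\pf Write the other edges as $Y_n$ and $Y_{n+1}$, where $Y_j=U^{(j)}V$. Let $k$
be as in Section~\ref{SJW}. By hypothesis
\[ Y_{n+1}\ov{Y_n}=U^{(n+1)}\,V\ov V\,\ov{U^{(n)}} \]
is a sum of exactly two irreducible bimodules. It contains
$U^{(n+1)}\ov{U^{(n)}}$, and the inclusion is proper unless $V$ is invertible.
Section~\ref{SJW} therefore leaves two cases.

\emph{Case 1: $n=0$ or $n=k-1$.} Then $Y_1\cong UY_0$, or
$Y_{k-1}\cong U_kY_k$, respectively. Up to rotation and conjugation, $\Delta'$
is a trivial triangle in which $U$ or $\ov U$ is one of the two factors. It is
of Temperley--Lieb type with respect to the other factor as well.

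\emph{Case 2: $V$ is invertible, and $n=1$ or $n=k-2$.} For $n=1$ we mutate
$Y_2$ to $G=Y_0$. For $n=k-2$ we mutate $Y_{k-2}$ to $G=Y_k$. In both cases
$G$ is invertible. Let $E$ be the edge other than $U$ which has not been
changed.

The product of $E$ with $G$ is irreducible. Hence, in the triangle with edges
$U,E,G$, the complement of $U$ is zero. We have reached a zero term from
$\Delta'$ by mutating first to $G$ and then the edge $U$, while keeping $E$
fixed. So $\Delta'$ is of Temperley--Lieb type with respect to $E$. \eop

\noindent\textbf{Proof of Corollary~\ref{Cfus}:\ }
By (\ref{Efac}), alternative (i) says that the type lies in $\cC$. This
excludes (ii), because $\cC$ is invariant under mutations.

Let $\Delta$ be a triangle with irreducible edges whose type is not in $\cC$.
If some edge has $\delta<2$, then $\Delta$ is of Temperley--Lieb type with
respect to that edge, by (\ref{Echain}) and Lemma~\ref{Lnum}(i).

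Otherwise we may arrange $2\le x\le y\le z$, and $m>4$. Let $Z'$ be the
complement of $Z$ in $XY$. If $Z'=0$, we are done. If $Z'$ had two irreducible
summands, Frobenius reciprocity would give $Y\oplus Y\subset\ov XZ'$. This
implies $xz'\ge2y$, contrary to Lemma~\ref{Lnum}(ii). Thus the mutated
triangle $\Delta'$ again has irreducible edges.

The triangle $\Delta'$ has the same value $m>4$, and the sum of its type is
smaller by at least $2\sqrt{m-4}$. By induction on the integer part of
$(x+y+z)/(2\sqrt{m-4})$, it is of Temperley--Lieb type with respect to some
edge. If that edge is $Z'$, Lemma~\ref{Lirr} applies, because the mutation of
$Z'$ is the irreducible bimodule $Z$. So in every case $\Delta'$ is of
Temperley--Lieb type with respect to $X$ or $Y$. The triangle $\Delta$ belongs
to the same sequence (\ref{Echain}), so it has the same property. \eop

\noindent\textbf{Proof of Corollary~\ref{Csq}:\ }
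Put $X={}_QL^2(M)_M$ and $Y={}_ML^2(M)_P$, so that $XY={}_QL^2(M)_P$. Let $p$
be the projection onto the closed span of $QP$. We show that $(X,Y,p)$ is a
triangle.

Choose an orthonormal Pimsner--Popa basis $(n_j)$ of $P$ as a left $N$-module.
It satisfies $\sum_jn_j^*n_j=[P:N]$, see \cite{PP}. The commuting square
condition gives $E_Q(n_in_j^*)=E_N(n_in_j^*)$, so this basis is orthonormal
over $Q$ as well. Writing $\pi(n)$ for right multiplication by $n$, we get
\[ p=\sum_j\pi(n_j)\,e_Q\,\pi(n_j)^* . \]

The functional $\Phi_{XY}$ is the restriction of the trace on $Q'$ which takes
the value $1$ at $e_Q$. The algebra $(Y,Y)$ consists of the operators $\pi(g)$
with $g\in P'\cap M$, and $\Phi_Y(\pi(g))=\tau(g)$, where $\tau$ is the trace
of $M$. Hence
\[ \Phi_Y\bigl(\Phi_X(p)\pi(g)\bigr)=\Phi_{XY}\bigl(p\,\pi(g)\bigr)
=\sum_j\tau(n_jgn_j^*)=[P:N]\,\tau(g). \]
Since $\Phi_Y$ is faithful, $\Phi_X(p)=[P:N]\one$. Interchanging left and
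right gives $\Psi_Y(p)=[Q:N]\one$.

So $(X,Y,p)$ is a triangle with ratio $[P:N]/\lambda(X)=r$. Its type is
$(\sqrt b,\sqrt a,r\sqrt{ab})$, and
\[ m(\sqrt b,\sqrt a,r\sqrt{ab})=a+b-r(1-r)\,ab . \]
The inequality $m\le4$ is (\ref{Esq}), and Theorem~\ref{Th}(i) completes the
proof. \eop

\end{document}
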